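\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\no}{\noindent}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Regularity of continuous CR mappings]{Regularity of continuous CR mappings from hypersurfaces of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous CR mapping between smooth pseudoconvex hypersurfaces of finite D'Angelo type in $\C^n$ is smooth. Of the pseudoconvex target we need only that it contain no complex curves, and its pseudoconvexity can be dropped wherever its Levi form is nonzero. We also obtain a local boundary regularity theorem for holomorphic mappings that are assumed neither proper nor continuous up to the boundary.
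\end{abstract}

\maketitle

\section{Introduction}

\no This article shows that continuity is enough to make a CR mapping between pseudoconvex hypersurfaces of finite type smooth. Throughout, $n \ge 2$, smooth means $C^\infty$, and type means the D'Angelo $1$-type.

\begin{thm}\label{main}
Let $f : M \to M'$ be a continuous CR mapping between smooth real hypersurfaces in $\C^n$, let $p \in M$ and put $p' = f(p)$. Suppose that $M$ is pseudoconvex and of finite type near $p$, that $M'$ contains no complex curves, and that $f$ is not constant on any neighbourhood of $p$. Assume that
\begin{enumerate}
\item[(a)] $M'$ is pseudoconvex near $p'$, or
\item[(b)] the Levi form of $M'$ at $p'$ is not zero.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(i)] $f$ is smooth near $p$.
\item[(ii)] $f$ is finite-to-one on $M$ near $p$, and extends to a proper holomorphic mapping of a one-sided neighbourhood of $p$ onto a one-sided neighbourhood of $p'$. The extension is transversal to $M'$.
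\item[(iii)] $M'$ is pseudoconvex near $p'$, and its type at $p'$ is at most the type of $M$ at $p$.
\end{enumerate}
\end{thm}

\begin{cor}\label{ft}
A nonconstant continuous CR mapping between connected smooth pseudoconvex hypersurfaces of finite type in $\C^n$ is smooth and locally finite-to-one.
\end{cor}

\no For such hypersurfaces, smoothness was proved by Bell \cite{Be3} when $f$ is a homeomorphism and by Bell--Catlin \cite{BC2} when the fibre $f^{-1}(p')$ is compact. The hypothesis on the fibre was then removed for particular classes: by Pinchuk--Tsyganov \cite{PT} for strongly pseudoconvex hypersurfaces, by Coupet--Sukhov \cite{CS} in $\C^2$, by Coupet--Gaussier--Sukhov \cite{CGS} for Lipschitz mappings between convex hypersurfaces, and by Gaussier \cite{G} for decoupled hypersurfaces; see also \cite{CPS}. Our starting point is the theorem of Balakumar--Verma \cite{BV}. There $f$ is Lipschitz, $M$ is $h$-extendible, and $M'$ is pseudoconvex of finite type, has Levi rank at least $n-2$, and has a defining function that is plurisubharmonic on the pseudoconvex side. Of these assumptions, case (a) of theorem \ref{main} keeps only pseudoconvexity, the finite type of $M$ and the absence of complex curves in $M'$.

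For real analytic hypersurfaces of finite type, Diederich--Pinchuk \cite{DP} proved that continuous CR mappings are analytic, without pseudoconvexity. In the smooth category corollary \ref{ft} appears to be new for every $n \ge 3$, even for Lipschitz mappings. Complex curves do have to be excluded. If $\gamma$ is an embedded analytic disc in $M'$ and $c>0$ is small, then $\gamma(c(1-z_n)^{3/2})$ is a CR mapping of the unit sphere into $M'$ which is $C^1$ but not $C^2$.

\medskip

The proof in \cite{BV} obtains compactness of the fibre by scaling, which requires good model domains. We use no scaling, and we prove smoothness before knowing anything about the boundary fibres. Extend $f$ holomorphically to the pseudoconvex side and let $u$ be its Jacobian determinant. For a proper mapping, $u$ is square integrable because the number of sheets is finite. Our main step, proposition \ref{L2}, gives square integrability with no bound on the number of sheets. Two integrations by parts, in the manner of Chern--Levine--Nirenberg \cite{CLN}, compare weighted integrals of $|u|^2$ with those of the minors of order $n-1$ of $f'$. One of them gains a small power of the weight from the finite type of $M$, and iteration removes the weight. This lets us localize Bell's Bergman projection argument \cite{Be1} and conclude that $u \cdot (h \circ f)$ is smooth up to $M$ for every polynomial $h$. A volume estimate shows that $u$ vanishes to finite order, and we can then divide by $u$ as in Bell--Catlin \cite{BC1} and Diederich--Forn\ae ss \cite{DF3}.

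\medskip

When the image is known to lie on one side of the target, this argument needs neither boundary continuity of $f$ nor any condition on the target besides smoothness.

\begin{thm}\label{cluster}
Let $D \subset \C^n$ be a domain which is smoothly bounded, pseudoconvex and of finite type near $p \in \pa D$, and let $U$ be a neighbourhood of $p$. Let $D' \subset \C^n$ be any bounded domain with smooth boundary. If $f : D \cap U \to D'$ is holomorphic and its cluster set on $\pa D \cap U$ lies in $\pa D'$, then $f$ extends smoothly to $\ov D$ near $p$. Moreover, {\rm (ii)} and {\rm (iii)} hold with $M = \pa D$ and $M' = \pa D'$.
\end{thm}

\no Theorem \ref{main} leaves open the case in which the Levi form vanishes at $p'$ and $M'$ is pseudoconvex from neither side near $p'$. There we prove only the following. For smoothness on dense open sets under differentiability hypotheses, in arbitrary codimension, see Lamel--Mir \cite{LM}.

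\begin{thm}\label{ae}
Let $M \subset \C^n$ be a smooth pseudoconvex hypersurface of finite type and $M' \subset \C^n$ any smooth hypersurface without complex curves. Then every continuous CR mapping $f : M \to M'$ is smooth outside a closed subset of $M$ of surface measure zero.
\end{thm}

\no Finally, for a smooth source we can remove the Lipschitz, Levi rank and plurisubharmonicity hypotheses from corollary 1.5 of \cite{BV}.

\begin{cor}\label{spc}
If in theorem \ref{main} or theorem \ref{cluster} the point $p$ is strongly pseudoconvex, then so is $p'$, and $f$ is a CR diffeomorphism near $p$.
\end{cor}

\section{Proof of theorem 1.1}

\no Take $p = 0$ and let $r$ be a defining function for $M$ near $0$ which is negative on the pseudoconvex side. Write
\[
B_s = B(0,s), \quad D_s = B_s \cap \{r<0\}, \quad M_s = B_s \cap M, \quad \de(z) = \dist(z,M).
\]
We work in $B_R$, where $R$ is so small that $D_s$ is connected for all $s \le R$ and every point of $M_R$ is of finite type; the latter is an open condition by \cite{D}. Let $\om = \ddb |z|^2$, and let $H_g(z;X) = \sum g_{z_j \bar z_k}(z) X_j \ov X_k$ denote the complex Hessian. We use four published results.

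\begin{enumerate}
\item[(F1)] (Catlin \cite[theorem 9.2]{C}.) There are $c, \ep_0 > 0$ and a neighbourhood $U$ of $0$ such that, for every small $t>0$, some smooth function $\lambda$ on $U \cap \{-t<r<0\}$ satisfies $|\lambda| \le 1$ and $\ddb \lambda \ge c t^{-\ep_0} \om$.
\item[(F2)] (Amar \cite{A}, Bell \cite{Be2}.) For every small $s>0$ there are $s'>0$ and a smoothly bounded pseudoconvex domain $\Omega$ with $D_{s'} \subset \Omega \subset D_s$.
\item[(F3)] (Kohn \cite{K}, Catlin \cite{C}; see also \cite{Be2}.) Let $P$ be the Bergman projection of a bounded pseudoconvex domain $\Omega$ with smooth boundary. If $g \in L^2(\Omega)$ is smooth up to the boundary near a point of finite type, then so is $Pg$.
\item[(F4)] (Baouendi--Treves \cite{BT}.) A continuous CR function on $M$ is a uniform limit of holomorphic polynomials on some $M_s$.
\end{enumerate}

\subsection{Plurisubharmonic barriers}
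Let $\rho$ be a defining function of a smooth hypersurface. Call a point $q$ of the hypersurface a \emph{Levi point} of $\{\rho<0\}$ if $H_\rho(q;X) \ge 0$ whenever $\pa\rho(q)X = 0$. At such a point $H_\rho(q;X) \ge -C|\pa\rho(q)X|\,|X|$ for all $X \in \C^n$. Hence, if $w$ is within distance $C_1|\rho(w)|$ of a Levi point, then
\begin{equation}\label{levi}
H_\rho(w;X) \ge -C\big( |\rho(w)|\,|X|^2 + |\pa\rho(w)X|\,|X| \big), \qquad X \in \C^n.
\end{equation}
On compact sets, $C$ depends only on $C_1$ and $\rho$. We need the computation of Diederich--Forn\ae ss \cite{DF1} in a pointwise form.

\begin{lem}\label{DF}
Suppose \eqref{levi} holds at $w$. Let $L = 1 + C + C^2$ and $q \in \C^n$.
\begin{enumerate}
\item[(a)] If $\rho(w)<0$, $0<\eta \le 2/3$ and $9\eta L^2|w-q|^2 \le 1$, then the complex Hessian of $-(-\rho\, e^{-L|\cdot - q|^2})^\eta$ is nonnegative at $w$.
\item[(b)] If $\rho(w)>0$ and $4L^2|w-q|^2 \le 1$, then the complex Hessian of $\rho^2 e^{2L|\cdot - q|^2}$ is nonnegative at $w$.
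\end{enumerate}
\end{lem}

\begin{proof}
Put $\xi = \pa\rho(w)X/\rho(w)$ and $b = L\sum (\ov w_j - \ov q_j)X_j$, so that $|b| \le L|w-q|\,|X|$. By \eqref{levi},
\[
H_\rho/|\rho| + L|X|^2 \ge -\tfrac14|\xi|^2 + |X|^2.
\]
In (a) the function is $-e^{-\eta\Psi}$ with $\Psi = -\log(-\rho) + L|\cdot-q|^2$. Its Hessian is a positive multiple of
\[
H_\Psi - \eta|\xi - b|^2 \ge \tfrac34|\xi|^2 + |X|^2 - \eta\big(\tfrac98|\xi|^2 + 9|b|^2\big) \ge 0.
\]
In (b) the function is $e^{2\Psi}$ with $\Psi = \log\rho + L|\cdot-q|^2$. Its Hessian is a positive multiple of
\[
H_\Psi + 2|\xi+b|^2 \ge -\tfrac54|\xi|^2 + |X|^2 + \tfrac43|\xi|^2 - 4|b|^2 \ge 0. \qedhere
\]
\end{proof}

\no Summing Catlin's weights to get a H\"older barrier is a known device (compare \cite{H}). Here is the version we use.

\begin{lem}\label{sigma}
After $R$ is decreased, there are $a \in (0,1)$ and a continuous function $\sigma$ on $D_R$ such that $-C\de^a \le \sigma < 0$ and $\ddb\sigma \ge \om$ as currents.
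\end{lem}

\begin{proof}
By lemma \ref{DF}(a), $g = -(-re^{-L|z|^2})^{1/2}$ is plurisubharmonic on $D_R$ for small $R$, and $|g| \approx \de^{1/2}$. By (F1) there is $b \in (0,1)$ such that for each small $t = 2^{-k}$ we have a smooth function $\lambda_t$ on $\{|g|<5t\}$ with $-1 \le \lambda_t \le 0$ and $\ddb\lambda_t \ge t^{-b}\om$. On that set put
\[
\sigma_t = \max\{ g + t\lambda_t,\ 3g,\ -4t \}.
\]
This equals $-4t$ where $|g| \ge 4t$, so it extends by that constant to a continuous plurisubharmonic function on $D_R$. We have $0 < -\sigma_t \le 4\min\{|g|,t\}$, and $\sigma_t = g + t\lambda_t$ on the layer $\{t/2<|g|<3t\}$. Thus $\sigma = \sum_t t^{b-1}\sigma_t$ converges uniformly, $0<-\sigma \lesssim |g|^b$, and $\ddb\sigma \ge \om$ on each layer. The layers cover $D_R$ once $R$ is decreased. Take $a = b/2$.
\end{proof}

Extend $\sigma$ by zero to $M_R$. Two modifications of it will be used. The first is $\psi_0 = 2\sigma - |z|^2$, for which
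\begin{equation}\label{psi0}
\ddb\psi_0 \ge \om, \qquad -C|z|^a \le \psi_0 < -|z|^2 \quad \text{on } D_R.
\end{equation}
The second depends on radii $s'<s<R$. Choose a smooth $k \ge 0$ with $k=0$ on $B_{s'}$ and $k=1$ off $B_s$. For large $N$, the negative function $\psi_1 = N\sigma - k$ on $D_R$ satisfies
\begin{equation}\label{psi1}
\ddb\psi_1 \ge \om, \qquad \psi_1 > -C_1\de^a \ \text{ on } D_{s'}, \qquad \{\psi_1 \ge -1\} \subset B_s.
\end{equation}

\begin{lem}\label{max}
For each $s<R$ there is $s'>0$ with the following property. If $g$ is continuous on $D_s \cup M_s$, plurisubharmonic on $D_s$ and nonpositive on $M_s$, then $g \le 0$ on $D_{s'}$.
\end{lem}

\begin{proof}
Let $\psi = \psi_0 + s^2/4$ and choose $s'$ with $\psi>0$ on $D_{s'}$. The set $\{\psi \ge 0\}$ is compact in $D_s \cup M_s$. If $g>0$ somewhere in $D_{s'}$, then $g\psi$ has a positive maximum on this set. The points where it is attained form a compact subset of the open set $\{g>0,\ \psi>0\} \subset D_s$. Mollifying $\psi$ near them gives a smooth strictly plurisubharmonic $\tilde\psi$ such that $g\tilde\psi$ has a local maximum at a point $z_0$ where both factors are positive.

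Since $n \ge 2$, the zero set of the Levi polynomial of $\tilde\psi$ at $z_0$ contains a nonconstant analytic disc centred at $z_0$. On a small punctured subdisc $\tilde\psi > \tilde\psi(z_0)$, and therefore $g<g(z_0)$. This contradicts the sub-mean value inequality.
\end{proof}

\subsection{Direct images of the barriers}\label{setting}
From here to the end of section \ref{finite} we work in the following setting.
\begin{enumerate}
\item[(S)] $D' = \{r'<0\}$ is a bounded domain with boundary $\Sigma$ and smooth defining function $r'$ on $\C^n$. The mapping $f : D_R \to \C^n$ is bounded and holomorphic, and
\[
\de_f(z) := \dist(f(z),\Sigma)
\]
tends to $0$ as $z$ tends to any point of $M_R$.
\end{enumerate}
The image of $f$ may meet both sides of $\Sigma$. Put $u = \det f'$. Our substitute for properness is an immediate consequence of (S):
\begin{equation}\label{cpt}
\ov B_s \cap \{\de_f \ge t\} \text{ is a compact subset of } D_R \text{ whenever } s<R,\ t>0.
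\end{equation}
Fix a ball $B'$ containing $\ov{D'}$ and $f(D_R)$, so large that each point of $f(D_R)$ is closer to $\Sigma$ than to $\pa B'$. Then $B' \sm \Sigma$ has finitely many components. Each is a smoothly bounded domain, and $D'$ is one of them.

Maximizing a barrier over the fibres and applying the Hopf lemma is classical for proper mappings (see \cite{DF2}, and \cite{Su} for local boundary estimates). Property \eqref{cpt} is enough for it.

\begin{lem}\label{push}
Let $\psi<0$ be continuous and plurisubharmonic on $D_R$. Suppose that $c>0$ and that $K = \{\psi \ge -c\}$ lies in $B_s$ for some $s<R$. Then each point of $K \sm f^{-1}(\Sigma)$ is isolated in its fibre, and
\[
V(w) = \sup\big( \{-c\} \cup \psi(f^{-1}(w)) \big)
\]
is a negative continuous plurisubharmonic function on $\C^n \sm \Sigma$.
\end{lem}

\begin{proof}
Fix $w \notin \Sigma$. By \eqref{cpt}, $K \cap f^{-1}(w)$ is compact. If an irreducible component of $f^{-1}(w)$ meets $K$, then $\psi$ attains a maximum on it and so is constant on it. That component then lies in $K$, is compact, and is therefore a point. Hence $K \cap f^{-1}(w)$ consists of finitely many isolated points $z_i$ of the fibre, possibly none.

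Choose a ball $W$ about $w$ and disjoint neighbourhoods $U_i$ of the $z_i$ such that each $f : U_i \to W$ is a finite branched covering. The function $V_i(w') = \max \psi(U_i \cap f^{-1}(w'))$ is continuous on $W$ and plurisubharmonic off the critical values, hence plurisubharmonic on $W$. By \eqref{cpt}, $K \cap f^{-1}(w') \subset \bigcup U_i$ for $w'$ near $w$. So near $w$ the function $V$ is the maximum of $-c$ and the $V_i$.
\end{proof}

\begin{lem}\label{upper}
Assume {\rm (S)}.
\begin{enumerate}
\item[(a)] Either $u \not\equiv 0$, or $f(D_s) \subset \Sigma$ for some $s>0$.
\item[(b)] $\de_f \lesssim \de^a$ on $D_{s'}$ for each $s'<R$.
\item[(c)] Let $G$ be a component of $B' \sm \Sigma$. If $z_j \to \zeta \in M_R$, $f(z_j) \in G$ and $f(z_j) \to q$, then $q$ is a Levi point of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply lemma \ref{push} to $\psi_1$ with $c=1$; in (c) take $s'>|\zeta|$.

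(a) The set $K$ contains $D_s$ for small $s$. If $f(K) \not\subset \Sigma$, then some point is isolated in its fibre, and so $u \not\equiv 0$.

(b) On each component $G$, the Hopf lemma gives $\dist(w,\pa G) \lesssim -V(w)$. So for $z \in D_{s'}$ with $f(z) \notin \Sigma$,
\[
\de_f(z) \lesssim -V(f(z)) \le -\psi_1(z) \lesssim \de(z)^a.
\]

(c) By (S), $q \in \Sigma$. Let $\rho = \pm r'$ be negative on $G$, and suppose that $q$ is not a Levi point. For $w$ near $q$ choose $X_w$, continuously in $w$, with $\pa\rho(w)X_w = 0$ and $H_\rho(w;X_w) \le -2$. Choose $Y_w$ continuously so that the Taylor expansion of $\rho$ along $\gamma_w(t) = w + tX_w + t^2Y_w$ has no $t^2$ term. Then
\[
\rho(\gamma_w(t)) \le \rho(w) - |t|^2 \quad \text{for } |t| \le t_0,
\]
with $t_0>0$ small and independent of $w$. For $w \in G$ near $q$ these discs lie in $G$, and their boundaries lie in one compact subset of $G$. The maximum principle gives $V(w) \le -c'<0$ for all such $w$. But $V(f(z_j)) \ge \psi_1(z_j) \to 0$, a contradiction.
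\end{proof}

\subsection{Square integrability of the Jacobian}
Let $\Lambda$ be the sum of the squared moduli of the minors of order $n-1$ of $f'$. The positive measures
\[
\mu = f^*\om^n, \qquad \nu = \om \wedge f^*\om^{n-1}
\]
have densities $|u|^2$ and $\Lambda$, up to dimensional constants.

\begin{prop}\label{L2}
Assume {\rm (S)} and $u \not\equiv 0$. Then for every $s<R$,
\[
\int_{D_s} \big( |u|^2 + \de_f^2\,\Lambda \big) < \infty.
\]
\end{prop}

\begin{proof}
Since $u \not\equiv 0$, the set $f^{-1}(\Sigma)$ has measure zero. It therefore suffices to integrate over $E_s = D_s \cap f^{-1}(G)$, where $G$ is a component of $B' \sm \Sigma$.

Solve the Dirichlet problem to find $\tau \in C^\infty(\ov G)$, zero on $\pa G$, such that $-\Delta\tau$ is nonnegative, compactly supported in $G$ and not identically zero. By the Hopf lemma, $\tau \approx \dist(\cdot,\pa G)$ and $\nabla\tau \ne 0$ on $\pa G$. Put $v = \tau \circ f$, so that $v \approx \de_f$ on $E_R$.

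Let $\Theta \in C^\infty(\mathbb R)$ vanish on a neighbourhood of $(-\infty,0]$, and let $\lambda$ be continuous on $D_R$ and zero off $B_s$ for some $s<R$. By \eqref{cpt}, the supports of $\lambda$ and $\Theta(v)$ meet in a compact subset of $E_R$. Since $f^*\om^{n-1}$ is closed, we can integrate by parts without boundary terms:
\begin{equation}\label{green}
\int_{E_R} \Theta(v)\, \ddb\lambda \wedge f^*\om^{n-1}
= \frac1{4n}\int_{E_R} \lambda \cdot \big( \Theta''(\tau)|\nabla\tau|^2 + \Theta'(\tau)\Delta\tau \big) \circ f \; d\mu .
\end{equation}
Here $\ddb\lambda$ is taken as a current, and we used $\ddb g \wedge \om^{n-1} = \frac1{4n}(\Delta g)\,\om^n$ in the target.

For $\alpha \ge 0$ consider the two statements
\begin{align*}
I(\alpha) &: \quad \int_{E_s} v^\alpha\,d\mu<\infty \ \text{ for all } s<R, \\
J(\alpha) &: \quad \int_{E_s} v^\alpha\,d\nu<\infty \ \text{ for all } s<R.
\end{align*}
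As $v$ is bounded, each remains true when $\alpha$ is increased. We must prove $I(0)$ and $J(2)$. The Cauchy estimates give $|f'| \lesssim \de^{-1}$ on $D_s$, and $v \lesssim \de^a$ by lemma \ref{upper}(b). So $I(2n/a)$ holds. Put $\ep = a/(2n)$.

\medskip

\no \emph{Step 1: $I(\alpha)$ implies $J(\alpha+2-\ep)$.} Fix $s'<s<R$. For small $t>0$ let $A_t = E_{s'} \cap \{t \le v \le 2t\}$. On the part of $A_t$ where $\de > t^{1/(2n)}$, we have $\Lambda \lesssim \de^{-2(n-1)} \le t^{-1}$.

For the remaining part take $\psi_1$ as in \eqref{psi1} and set
\[
\lambda = \max\{\psi_1 + C_1t^\ep,\ 0\}.
\]
This function is plurisubharmonic, satisfies $0 \le \lambda \le C_1t^\ep$, and vanishes off $B_s$ when $t$ is small. We have $\ddb\lambda \ge \om$ on the open set $\{\lambda>0\}$, which contains $D_{s'} \cap \{\de \le t^{1/(2n)}\}$. Use \eqref{green} with $\Theta(x) = \theta(x/t)$, where $0 \le \theta \in C_c^\infty((1/2,4))$ and $\theta = 1$ on $[1,2]$. The left side is at least the $\nu$-measure of the remaining part of $A_t$, and the bracket on the right is $O(t^{-2})$. Adding the two parts gives
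\[
\nu(A_t) \lesssim t^{-1} + t^{\ep-2}\,\mu\big(E_s \cap \{t/2 \le v \le 4t\}\big),
\]
with a constant independent of $t$. Multiply by $t^{\alpha+2-\ep}$ and sum over small $t = 2^{-k}$. The first terms are summable because $\ep<1$, and the second terms are summable by $I(\alpha)$. The part of $E_{s'}$ not covered by these $A_t$ is relatively compact in $D_R$ by \eqref{cpt}. This proves $J(\alpha+2-\ep)$.

\medskip

\no \emph{Step 2: $J(\alpha+2)$ implies $I(\alpha)$.} Fix $s'<s<R$ and $0 \le \chi \in C_c^\infty(B_s)$ with $\chi = 1$ on $B_{s'}$. Let $\kappa$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\Theta_j$ to be zero for $x \le 0$ and to satisfy $\Theta_j''(x) = x^\alpha\kappa(jx)$ for $x>0$. Then $0 \le \Theta_j' \le x^{\alpha+1}$ and $0 \le \Theta_j \le x^{\alpha+2}$ for $x>0$.

Use \eqref{green} with $\lambda = \chi$ and $\Theta = \Theta_j$. Since $-C\om \le \ddb\chi \le C\om$, the left side is at most $C\int_{E_s} v^{\alpha+2}d\nu$. The term containing $\Delta\tau$ is bounded independently of $j$, because by \eqref{cpt} it is supported in a fixed compact subset of $D_R$. Monotone convergence gives
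\[
\int_{E_{s'}} v^\alpha\, \big(|\nabla\tau|^2 \circ f\big)\,d\mu<\infty.
\]
Now $|\nabla\tau|$ is bounded below where $\tau$ is small, and the rest of $E_{s'}$ is relatively compact in $D_R$. This proves $I(\alpha)$.

\medskip

Together the two steps show that $I(\alpha)$ implies $I(\max\{\alpha-\ep,0\})$. Finitely many repetitions give $I(0)$, and step 1 then gives $J(2)$.
\end{proof}

\subsection{Smoothness of $u \cdot (h \circ f)$}

\begin{prop}\label{bell}
Assume {\rm (S)} and $u \not\equiv 0$. There is $s>0$ such that $u \cdot (h \circ f)$ is smooth on $D_s \cup M_s$ for every holomorphic polynomial $h$.
\end{prop}

\begin{proof}
By (F2), choose $s>0$ and a smoothly bounded pseudoconvex domain $\Omega$ with $D_{2s} \subset \Omega \subset D_{R/2}$. Fix $\chi \in C_c^\infty(B_{2s})$ with $\chi = 1$ on $B_s$. These choices do not depend on $h$.

We first recall Bell's construction \cite{Be1}. Write $dw = dw_1 \wedge \dots \wedge dw_n$, and take a smooth $(n-1,0)$-form $\vartheta$ on $\C^n$ with $\pa r' \wedge \vartheta = dw$ near $\Sigma$. Start with $\beta_0 = 0$. If $h\,dw - \pa\beta_k = (r')^k b_k\,dw$ with $b_k$ smooth, then
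\[
\beta_{k+1} = \beta_k + \frac{(r')^{k+1}b_k}{k+1}\,\vartheta
\]
has the same property with $k+1$ in place of $k$. Borel's lemma now provides a smooth $(n-1,0)$-form $\beta$ and a smooth function $\phi$ on $\C^n$ such that
\[
\pa\beta = (h-\phi)\,dw,
\]
the coefficients of $\beta$ vanish on $\Sigma$, and $\phi$ vanishes to infinite order on $\Sigma$.

Define functions $F$, $\Phi$ and $Q$ on $\Omega$ by
\[
F = u \cdot (h \circ f), \qquad \Phi = u \cdot (\phi \circ f), \qquad Q\,dz = \pa\chi \wedge f^*\beta.
\]
Since $|f^*\beta|^2 \lesssim \de_f^2\Lambda$, all three lie in $L^2(\Omega)$ by proposition \ref{L2}. Each derivative of $f$ is bounded by a power of $1/\de$. By lemma \ref{upper}(b), each derivative of $\phi$, evaluated at $f(z)$, is $O(\de(z)^N)$ for every $N$. Hence $\Phi$ is smooth on $D_s \cup M_s$.

With $\kappa$ as before, put $\kappa_j = \kappa(j|r' \circ f|)$. By \eqref{cpt} the smooth form $\kappa_j\chi f^*\beta$ has compact support in $\Omega$. Integration by parts shows that the coefficient of
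\[
\pa(\kappa_j\chi f^*\beta) = \kappa_j\big(Q + \chi(F-\Phi)\big)\,dz + \chi\,\pa\kappa_j \wedge f^*\beta
\]
is orthogonal to all holomorphic functions in $L^2(\Omega)$. The last term equals $\pm\chi\, j\kappa'(j|r' \circ f|)\, f^*(\pa r' \wedge \beta)$. Here $\pa r' \wedge \beta$ is an $(n,0)$-form of size $O(|r'|)$, so this term is bounded by $C|u|$ uniformly in $j$. It is supported where $1/j \le |r' \circ f| \le 2/j$, so it tends to zero in $L^2(\Omega)$ by dominated convergence. Also $\kappa_j \to 1$ almost everywhere.

It follows that the Bergman projection $P$ of $\Omega$ annihilates $Q + \chi(F-\Phi)$. Since $PF = F$, we obtain
\[
F = P\big( (1-\chi)F - Q + \chi\Phi \big).
\]
The function in brackets equals $\Phi$ on $D_s$. By (F3), $F$ is smooth on $D_s \cup M_s$.
\end{proof}

\subsection{The order of vanishing of the Jacobian}
We now assume that the image lies on one side of $\Sigma$. Although $D'$ need not be pseudoconvex, it turns out that \eqref{levi} holds on the image, and that is all we need. Let $z_t$ be the point at distance $t$ from $0$ on the inner normal to $M$.

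\begin{prop}\label{order}
Assume {\rm (S)}, $u \not\equiv 0$ and $f(D_R) \subset \ov{D'}$.
\begin{enumerate}
\item[(a)] There is $s_1>0$ such that $f(D_{s_1}) \subset D'$ and \eqref{levi} holds for $\rho = r'$, with one constant, at all points of $f(D_{s_1})$.
\item[(b)] There is $N$ such that $\int_{D_s}|u|^2 \gtrsim s^N$ for all small $s$. In particular, $u$ does not vanish to infinite order at $0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $Z = \{u=0\} \subset D_R$, and let $S \subset \Sigma$ be the set of Levi points of $D'$. Off $Z$ the mapping $f$ is open, so it takes values in $D'$ there. Fix $s_0<R$ and put $T = \Sigma \cap \ov{f(D_{s_0})}$.

Any $q \in T$ is the limit of a sequence $f(\zeta_j)$, where $\zeta_j \in D_{s_0} \sm Z$ converges to some $\zeta \in D_R \cup M_R$. If $\zeta \in D_R$, then $\zeta \in Z$. Otherwise $q \in S$ by lemma \ref{upper}(c). Thus $T \subset S \cup f(Z)$. The set $Z$ has zero $(2n-1)$-dimensional measure, and hence so has $f(Z)$. Therefore $T \sm S$ has harmonic measure zero for $D'$.

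Let $V$ be the function of lemma \ref{push} for $\psi = \psi_0$ and $c = s_0^2$. It is negative and subharmonic on $D'$, and equals $-s_0^2$ near each point of $\Sigma \sm T$. Writing $m_w$ for the harmonic measure of $D'$ at $w$, we get
\[
V(w) \le -s_0^2\, m_w(\Sigma \sm T) \le -s_0^2\, m_w(\Sigma \sm S), \qquad w \in D'.
\]
The Poisson kernel of the smooth domain $D'$ is bounded below by a constant times $\dist(w,\Sigma)|w-q|^{-2n}$. So the part of $\Sigma$ within distance $2\dist(w,\Sigma)$ of $w$ has $m_w$-measure at least some fixed $c_0>0$.

Choose $s_1$ so that $\psi_0>-c_0s_0^2$ on $D_{s_1}$. If $z \in D_{s_1}$ and $w = f(z) \in D'$, then $V(w) \ge \psi_0(z) > -c_0s_0^2$. Hence $S$ has a point within distance $2\dist(w,\Sigma)$ of $w$, and \eqref{levi} holds at $w$ with a uniform constant.

By lemma \ref{DF}(a), with $q=0$ and $\eta$ small, the function
\[
g = -\big( -(r' \circ f)\, e^{-L|f|^2} \big)^\eta
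\]
is plurisubharmonic on $D_{s_1} \sm Z$. Being continuous, it is plurisubharmonic on $D_{s_1}$. It is nonpositive and not identically zero, so it is negative. Thus $f(D_{s_1}) \subset D'$.

\medskip

(b) The Hopf lemma applied to $g$ gives $\de_f(z_t) \gtrsim t^{1/\eta}$. Given a small $s$, put $t = c_1s^{2/a}$, where $c_1$ is chosen by \eqref{psi0} so that $\psi_0(z_t) \ge -s^2/2$. Let $W \subset D'$ be the ball of radius $\de_f(z_t)$ about $f(z_t)$. By \eqref{psi0} again, $V \le -s^2$ off $f(D_s)$. The sub-mean value inequality gives
\[
-\frac{s^2}2 \le V(f(z_t)) \le -s^2\,\frac{\vol(W \sm f(D_s))}{\vol W}.
\]
So $f(D_s)$ covers at least half of $W$, and
\[
\int_{D_s}|u|^2 \ge \vol f(D_s) \ge \tfrac12\vol W \gtrsim s^{4n/(a\eta)}. \qedhere
\]
\end{proof}

\subsection{Division by the Jacobian}
The next lemma is a local form of the division theorem of \cite{BC1} and \cite{DF3}. We give a short proof. Its second half is modelled on Seidenberg's theorem \cite{Se} that derivations preserve the complete integral closure of a ring.

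\begin{lem}\label{div}
Let $\mathcal A$ be the ring of holomorphic functions on $D_s$ that are smooth on $D_s \cup M_s$. Suppose that $u \in \mathcal A$ does not vanish to infinite order at $0$. If $g$ is holomorphic on $D_s$ and $ug^k \in \mathcal A$ for all $k \ge 0$, then $g$ is smooth up to $M$ near $0$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the set of holomorphic functions $g$ on $D_s$ for which there is $N \ge 1$ with $u^Ng^k \in \mathcal A$ for all $k \ge 0$. We first show that every $g \in \mathcal B$ is $O(\de^{-1/2})$ on $D_{s'}$, with $s'$ independent of $g$.

The Taylor series of $u$ at $0$ is nonzero and does not involve $\bar z$. So there are $m \ge 0$ and a unit vector $X$ such that the $m$-th complex derivative of $u$ in the direction $X$ is bounded away from zero near $0$. For $z \in D_{s'}$ with $s'$ small, and $|t| \le \de(z)/2$,
\[
u(z+tX) = P_z(t) + O(|t|^{m+1}),
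\]
where $P_z$ is a polynomial of degree $m$ whose leading coefficient is bounded away from zero. Some circle about $t=0$, with radius between $\de(z)/4$ and $\de(z)/2$, stays at distance at least $\de(z)/(8m+8)$ from all roots of $P_z$. If $s'$ is small enough, then $|u(z+tX)| \gtrsim \de(z)^m$ on this circle. For $g \in \mathcal B$ the maximum principle now gives $|g(z)|^k \le C_k\de(z)^{-mN}$. Taking $k>2mN$ proves the claim.

Next we show that $\mathcal B$ is closed under $\pa_j = \pa/\pa z_j$. Let $g \in \mathcal B$, with exponent $N$. Differentiate $u(\zeta)^N(g(\zeta)-g(z))^k$ exactly $k$ times in $\zeta_j$, set $\zeta = z$, and multiply by $u(z)^N$. The result is
\[
k!\,u^{2N}(\pa_jg)^k = \sum_{l=0}^k (-1)^{k-l}\binom kl \big(u^Ng^{k-l}\big)\,\pa_j^k\big(u^Ng^l\big).
\]
The right side lies in $\mathcal A$, so $\pa_jg \in \mathcal B$.

Hence all derivatives of $g$ are $O(\de^{-1/2})$ on $D_{s'}$. Integrating along segments parallel to the normal at $0$ shows that they are all bounded on one smaller one-sided neighbourhood of $0$. So $g$ is smooth up to $M$ there.
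\end{proof}

\subsection{Finiteness of the fibres}\label{finite}
Once smoothness is known, the remaining assertions follow by familiar arguments (compare \cite{BC2}). The proof of transversality is that of Forn\ae ss \cite{F}.

\begin{prop}\label{oneside}
Assume {\rm (S)}, $u \not\equiv 0$ and $f(D_R) \subset \ov{D'}$. Then $f$ is smooth on $D_s \cup M_s$ for some $s>0$, and conclusions {\rm (ii)} and {\rm (iii)} of theorem \ref{main} hold with $M' = \Sigma$.
\end{prop}

\begin{proof}
By propositions \ref{bell} and \ref{order}(b), lemma \ref{div} applies to each component of $f$. This proves smoothness. Translate the target so that $p' = f(0) = 0$.

\medskip

\no \emph{Transversality.} Since $r' \circ f$ vanishes on $M_s$, we have $r' \circ f = Ar$ with $A \ge 0$ smooth up to $M_s$. By proposition \ref{order}(a) and lemma \ref{DF}(a), the function $-(-(r' \circ f)e^{-L|f|^2})^{2/3}$ is negative and plurisubharmonic on $D_s$ for small $s$. The Hopf lemma gives $|r'(f(z_t))| \gtrsim t^{3/2}$. If $A(0)$ were zero, the left side would be $O(t^2)$. So $A(0)>0$, which is transversality. Decrease $s$ so that $A>0$ on $D_s \cup M_s$.

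\medskip

\no \emph{Finiteness.} Denote Taylor series at $0$ by hats. The components of $\hat f$ lie in $\C[[z]]$. If the ideal they generate contained no power of the maximal ideal, there would be a nonzero formal curve $\hat\gamma$ through $0$ with $\hat f \circ \hat\gamma = 0$. Since $A(0) \ne 0$, this would give $\hat r \circ \hat\gamma = 0$, and the truncations of $\hat\gamma$ would contradict finite type. So the ideal contains $z_1^N, \dots, z_n^N$ for some $N$, and Taylor's formula yields $|f(z)| \gtrsim |z|^N$ near $0$. The same argument applies at each point of $M_s$. Hence the fibres of $f$ on $M_s$ are discrete, and those on $M_{s/2}$ are finite.

\medskip

\no \emph{Properness and pseudoconvexity.} Decrease $s$ so that $f$ is continuous on $\ov{D_s}$ and vanishes there only at $0$. Let $W$ be a small ball about $0$ that misses $f(\ov{D_s} \cap \pa B_s)$ and has connected intersection with $D'$. Then
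\[
f : D_s \cap f^{-1}(W) \to D' \cap W
\]
is proper, and hence onto. It follows that each point of $\Sigma \cap W$ is a limit of values $f(\zeta_j)$ with $\zeta_j$ converging to a point of $M_s$. By lemma \ref{upper}(c) it is a Levi point of $D'$.

\medskip

\no \emph{The type.} Let $m$ be the type of $M$ at $0$, and let $F$ be the Taylor polynomial of $f$ of some degree $k>\max\{m,N\}$. Then $F$ is a finite holomorphic germ. After extending $A$ smoothly across $M$, we have $r' \circ F = Ar + O(|z|^{k+1})$. Given a nonconstant holomorphic curve $\gamma'$ through $0$, parametrize a branch of $\{(z,t) : F(z) = \gamma'(t)\}$ to get a curve $\gamma$ through $0$ and $l \ge 1$ with $F(\gamma(t)) = \gamma'(t^l)$. Then $\ord\gamma \le l\ord\gamma'$. Since $\ord(r \circ \gamma) \le m\ord\gamma<(k+1)\ord\gamma$, we get
\[
l\ord(r' \circ \gamma') = \ord(r \circ \gamma) \le m\,l\ord\gamma'.
\]
So the type of $\Sigma$ at $0$ is at most $m$.
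\end{proof}

\subsection{Passage to CR mappings}\label{CR}
Let $f : M \to M'$ be a continuous CR mapping which is not constant near $0$, where $M'$ is smooth and contains no complex curves. By (F4), $f$ is a uniform limit of polynomial mappings $P_j$ on some $M_s$. Lemma \ref{max}, applied to $|P_j-P_k| - \sup_{M_s}|P_j-P_k|$, shows that they converge uniformly on $D_{s'} \cup M_{s'}$. After decreasing $R$, we may thus regard $f$ as bounded and continuous on $D_R \cup M_R$ and holomorphic on $D_R$.

Either side of $M'$ coincides near $p'$ with a bounded smooth domain $D'$. To see this, flatten $M'$ by a local diffeomorphism and take a small smooth convex body with a flat face. For either choice of side, (S) holds once $R$ is small. Moreover $u \not\equiv 0$. Otherwise lemma \ref{upper}(a) would give a nonconstant holomorphic mapping of some $D_s$ into $M'$, and so a complex curve in $M'$. Hypotheses (a) and (b) have not been used so far.

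By proposition \ref{oneside}, it remains to choose the side so that $f(D_s) \subset \ov{D'}$ for some $s>0$.

In case (a), let $D'$ be the pseudoconvex side. Then \eqref{levi} holds for $r'$ on a full neighbourhood of $p'$. By lemma \ref{DF}(b), the continuous nonnegative function
\[
g(w) = \max\{r'(w),0\}^2\, e^{2L|w-p'|^2}
\]
is plurisubharmonic near $p'$ wherever it is positive, and hence on a neighbourhood of $p'$. Since $g \circ f = 0$ on $M$ near $0$, lemma \ref{max} gives $g \circ f = 0$ on some $D_s$. That is, $f(D_s) \subset \ov{D'}$.

In case (b), choose the side so that the Levi form of $r'$ at $p'$ has a positive eigenvalue. Let $G$ be the component of $B' \sm \Sigma$ on the other side near $p'$. Then $p'$ is not a Levi point of $G$. By lemma \ref{upper}(c) and the continuity of $f$, the set $f(D_s)$ misses $G$ for small $s$, and so lies in $\ov{D'}$. This proves theorem \ref{main}. \qed

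\begin{proof}[Proof of corollary \ref{ft}]
A hypersurface of finite type contains no complex curves, so theorem \ref{main} applies at each point near which $f$ is not constant. The set of such points is closed, and by conclusion (ii) it is open. It is nonempty because $f$ is nonconstant and the source is connected. Hence it is the whole source.
\end{proof}

\section{Proof of theorem 1.3}

\no Take $p=0$, let $M$ be $\pa D$ near $0$, and choose $R$ with $B_R \subset U$. The cluster set hypothesis gives (S). Since $f(D_R) \subset D'$, lemma \ref{upper}(a) shows that $u \not\equiv 0$. Proposition \ref{oneside} now gives all the assertions. \qed

\begin{proof}[Proof of corollary \ref{spc}]
By the proof of proposition \ref{oneside}, $r' \circ f = Ar$ with $A(0)>0$. Differentiating at $0$ gives $\pa r'(p')f'(0) = A(0)\,\pa r(0)$ and
\[
H_{r'}(p';f'(0)X) = A(0)\,H_r(0;X) \quad \text{whenever } \pa r(0)X = 0.
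\]
If $f'(0)X = 0$, the first identity shows that $X$ is complex tangential, and the second shows that $X=0$. So $f'(0)$ is invertible and carries one complex tangent space onto the other. The second identity then shows that the Levi form at $p'$ is positive definite.
\end{proof}

\section{Proof of theorem 1.4}

\no The set of points of $M$ near which $f$ is not smooth is closed, so it suffices to show that it has measure zero near each point, say $0$. We may assume that $f$ is not constant near $0$. The first two paragraphs of section \ref{CR} then give (S) and $u \not\equiv 0$.

Proposition \ref{bell} does not require the image to lie on one side of $\Sigma$. It shows that $u$ and $uf_1, \dots, uf_n$ are smooth on some $D_s \cup M_s$. So $f$ is smooth near each point of $M_s$ where $u \ne 0$. By the boundary uniqueness theorem for holomorphic functions, the zero set of $u$ in $M_s$ has surface measure zero. \qed

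\end{document}
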